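\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\gap}{\mathtt{gap}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\var}{Var}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Mixing of critical Kawasaki dynamics]{Kawasaki dynamics for the critical planar Ising model\\ mixes in polynomial time}
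\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kawasaki dynamics is the standard stochastic evolution of the Ising model with conserved magnetization. On an $n\times n$ box, its inverse spectral gap has been known since the 1990s to be of order $n^2$ above the critical temperature and exponentially large at low temperature. At the critical point it is predicted to grow like $n^{15/4}$, but no polynomial upper bound has been available.

We prove that at $\beta=\beta_c$ the inverse gap and the mixing time are at most polynomial in $n$, uniformly in the magnetization and in the boundary condition. We also prove a lower bound of the predicted order $n^{15/4}$ at zero magnetization. The proof follows the idea of Lubetzky and Sly, who treated Glauber dynamics by turning crossing estimates into a bounded loss at each scale. To carry it through the conservation law we establish two-sided local limit estimates for the near-critical magnetization under arbitrary boundary conditions.
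\end{abstract}

\maketitle

\section{Introduction}

When the Ising model describes a lattice gas or a binary alloy, the plus spins are particles and their number cannot change. The natural evolution is then the one proposed by Kawasaki~\cite{Kawasaki} in 1966, in which neighboring sites exchange their spins. It is the basic lattice example of ``model B'' in the theory of dynamic critical phenomena~\cite{HH}. For a half-filled $n\times n$ box with free boundary, the expected behavior of its inverse spectral gap is as follows.
\begin{itemize}
\item For $\beta<\beta_c$ it has the diffusive order $n^2$.
\item At $\beta_c$ it has order $n^{z}$, where $z=4-\frac14=\frac{15}4$.
\item For $\beta>\beta_c$ it is exponential in $n$.
\end{itemize}
The first statement, and the third for large $\beta$, were proved in the 1990s. For the non-conservative Glauber dynamics, a polynomial bound at $\beta_c$ was obtained by Lubetzky and Sly~\cite{LS} in 2010. For Kawasaki dynamics at $\beta_c$ we know of no earlier sub-exponential upper bound. Our main result is a polynomial one.

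\begin{maintheorem}\label{thm-main}
Let $n\ge3$, and let $\Lambda$ be either the $n\times n$ torus or an $n\times n$ box in $\Z^2$ with any fixed, free or mixed boundary condition. Consider Kawasaki dynamics for the Ising model on $\Lambda$ at $\beta_c=\frac12\log(1+\sqrt2)$ with $k$ plus spins, where $0<k<n^2$. Its spectral gap and its worst-case total-variation mixing time satisfy
\[ \gap^{-1}\le n^C\qquad\text{and}\qquad t_{\mathrm{mix}}\le n^C \]
for an absolute constant $C$.
\end{maintheorem}

In Section~\ref{sec-lower} we complement this with the lower bound $\gap^{-1}\ge c\min\{n^{15/4},\,n^2|m|^{-14}\}$, where $m=2k/n^2-1$ is the magnetization per site, assumed bounded away from $\pm1$. At half filling the dynamics is therefore slower than diffusive by a power of $n$, and by no more than a power.

\begin{remark*}
The exponent $C$ produced by our proof is large. We do not prove that $15/4$ is the true exponent.
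\end{remark*}

\subsection{Background and previous work}
Let $\G$ be either $\Z^2$ or a torus $(\Z/n\Z)^2$ with $n\ge3$, and let $U\subset\G$ be finite, with outer vertex boundary $\partial U$. A boundary condition is an element $\tau\in\{-1,0,1\}^{\partial U}$, where $0$ stands for a free boundary site. The weight of $\sigma\in\{\pm1\}^U$ is
\[ w(\sigma)=\exp\Big(\beta\sum_{\{x,y\}\subset U,\ x\sim y}\sigma_x\sigma_y+\beta\sum_{x\in U,\ y\in\partial U,\ x\sim y}\sigma_x\tau_y\Big). \]
We call plus spins \emph{particles}, and put $\eta_x=(1+\sigma_x)/2$, $N_A=\sum_{x\in A}\eta_x$ and $N=N_U$. The grand canonical measure, the canonical measure and the canonical partition function are
\[ \mu_{U,h}^\tau(\sigma)\propto w(\sigma)e^{hN(\sigma)},\qquad \nu_{U,k}^\tau=\mu_{U,h}^\tau(\,\cdot\mid N=k),\qquad Z_U^\tau(k)=\sum_{\sigma:N(\sigma)=k}w(\sigma). \]
The parameter $h$ is twice the usual external field, and $\nu_{U,k}^\tau$ does not depend on it.

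Let $\sigma^{xy}$ be $\sigma$ with the spins at $x$ and $y$ exchanged, and let $\nabla_{xy}f(\sigma)=f(\sigma^{xy})-f(\sigma)$. For each edge $xy$ of $\Lambda$, Kawasaki dynamics jumps from $\sigma$ to $\sigma^{xy}$ at rate $c_{xy}(\sigma)=w(\sigma^{xy})/(w(\sigma)+w(\sigma^{xy}))$. It is reversible for $\nu=\nu_{\Lambda,k}^\tau$, and
\begin{equation}\label{eq-gap}
\gap=\inf_f\frac{\cE(f)}{\var_\nu(f)},\qquad \cE(f)=\frac12\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\nu\big(c_{xy}(\nabla_{xy}f)^2\big).
\end{equation}
Any other reversible rates bounded away from $0$ and $\infty$ give the same gap up to constants.

\subsubsection*{High temperature regime}
Lu and Yau~\cite{LY} proved that the gap has order $n^{-2}$ under a strong spatial mixing hypothesis on the grand canonical measures. See also Cancrini and Martinelli~\cite{CM}, and~\cite{Yau,CMR} for the log-Sobolev inequality. In two dimensions the hypothesis holds for all $\beta<\beta_c$~\cite{MOS,SS}, and it fails at $\beta_c$. Bauerschmidt, Bodineau and Dagallier~\cite{BBD} gave a spectral criterion that applies on general graphs. Kuchukova, Pappik, Perkins and Yap~\cite{KPPY} proved rapid mixing on bounded-degree graphs below the tree uniqueness threshold. Neither result reaches the critical point of $\Z^2$.

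\subsubsection*{Low temperature regime}
Cancrini, Cesi and Martinelli~\cite{CCM} showed that for large $\beta$, free boundary and density in the coexistence interval, the gap is exponentially small in $n$.

\subsubsection*{Critical temperature}
The polynomial upper bounds at criticality that we know of concern non-conservative dynamics. The method of~\cite{LS} was extended to planar Potts models by Gheissari and Lubetzky~\cite{GL}. Bauerschmidt and Dagallier~\cite{BD} treated Glauber dynamics for the Ising model in dimensions $d\ge5$, using a correlation inequality of Ding, Song and Sun~\cite{DSS} that we also need. The corresponding question for Kawasaki dynamics near $\beta_c$ in $d\ge5$ is posed in~\cite{BBD}. The lower bound on the relaxation time of a conserved quantity by $n^2$ times the susceptibility is classical in physics~\cite{Kawasaki,HH}. Our lower bound is a rigorous version of it for the canonical measure.

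\subsection{Main techniques}
The key idea of~\cite{LS} is that polynomial mixing does not require decay of correlations. It suffices that two well-separated parts of a box decouple with probability bounded away from zero under every boundary condition. A block-dynamics recursion (see~\cite{Martinelli}) then loses a constant factor at each of $O(\log n)$ scales. The decoupling comes from the crossing estimates of Duminil-Copin, Hongler and Nolin~\cite{DHN} for the FK representation.

Conditioning on $N=k$ obstructs this argument in three ways. The canonical measure is not monotone, so the FK coupling is unavailable. Disjoint blocks remain dependent, since they share their particles. Finally, a sub-block can have any density, so all values of $h$ enter even if $\Lambda$ is half filled.

We first combine the crossing estimates with the inequality of~\cite{DSS} to show that, in any external field, well-separated sets are independent up to a bounded factor (Theorem~\ref{thm-ratio}). Next we show that $N$ takes each value near its mean with probability of order $1/s$, where $s$ is its standard deviation (Theorem~\ref{thm-local}). In two dimensions, changing all the spins on a line moves the conditional mean of $N$ by only $O(s)$. Hence conditioning on $N=k$ changes the law of the spins on a pair of lines by a bounded factor, and the decoupling survives. This lets us cut blocks at bounded cost. A second step, based on approximate log-concavity of $Z_U^\tau(k)$, reduces a system of several blocks that share their particles to systems of two blocks. The number of blocks thus stays bounded throughout the recursion.

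\section{Preliminaries}

Unless stated otherwise, $\beta=\beta_c$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on the size of the system, the number of particles or the boundary condition.

We write $d$ for the $\ell^\infty$ distance on $\G$. A \emph{rectangle} is a product of two intervals, and its side-lengths are counted in sites. On the torus an interval may be a whole cycle, in which case we say that this side \emph{wraps}. An \emph{$\ell$-block} is a rectangle with both side-lengths in $[\ell,8\ell]$. Two sets are \emph{separated} if they are disjoint and no edge joins them.

\subsection{Variance and block dynamics}
For a probability measure $\pi$ on $\{\pm1\}^U$ and $V\subset U$, let
\[ \cV_V(f)=\pi\big(\var_\pi(f\mid\sigma_{U\setminus V})\big). \]
This is the Dirichlet form of resampling $V$, and it is increasing in $V$.

\begin{fact}\label{fact-two}
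Let $A,A'\subset U$. Suppose that $\pi(\sigma_A=a,\sigma_{A'}=a')\ge\kappa\,\pi(\sigma_A=a)\pi(\sigma_{A'}=a')$ for all $a,a'$. Then $\var_\pi(f)\le\frac3\kappa\big(\cV_{U\setminus A}(f)+\cV_{U\setminus A'}(f)\big)$ for all $f$.
\end{fact}

\begin{proof}
Put $u=\pi(f\mid\sigma_A)$ and $v=\pi(f\mid\sigma_{A'})$. Comparison with the product of the two marginals gives $\kappa\var(u)\le\pi((u-v)^2)\le2\cV_{U\setminus A}(f)+2\cV_{U\setminus A'}(f)$. Also $\var(f)=\var(u)+\cV_{U\setminus A}(f)$.
\end{proof}

We use three further standard facts (see~\cite[Chapters 12--14 and 20]{LP}). First, if two measures are within a factor $K$ of each other pointwise, then so are their variances and their expected conditional variances. Second, if one step of a reversible chain on a finite metric space can be coupled so that the expected distance contracts by a factor $1-\kappa$, then the gap is at least $\kappa$. For a graph metric it is enough to check this for adjacent states. Third, $t_{\mathrm{mix}}\le C\,\gap^{-1}\log(e/\min_\sigma\nu(\sigma))$, which for Kawasaki dynamics on $\Lambda$ is at most $Cn^2\gap^{-1}$.

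\subsection{Correlation inequalities}
Consider a ferromagnetic Ising model on a finite graph with external fields $g=(g_x)$. Its law $p$ is log-supermodular, meaning that $p(\sigma\vee\sigma')p(\sigma\wedge\sigma')\ge p(\sigma)p(\sigma')$, and so is each of its marginals~\cite{KR}. In particular the FKG inequality and monotonicity in the boundary condition hold. The GHS inequality~\cite{GHS} states that $\partial^2\langle\sigma_z\rangle/\partial g_x\partial g_y\le0$ when all fields are nonnegative. Fields of arbitrary signs are handled by the following result.

\begin{theorem}[{\cite[Corollary 1.3]{DSS}}]\label{thm-DSS}
For any fields $g$ and any vertices $x,y$, the covariance of $\sigma_x$ and $\sigma_y$ is at most the value of $\langle\sigma_x\sigma_y\rangle$ in the model with the same couplings and no field.
\end{theorem}

\subsection{FK model and critical estimates}
With no field, $\langle\sigma_x\sigma_y\rangle$ is the probability that $x$ and $y$ are connected in the associated FK model with cluster weight $2$. That model satisfies the FKG inequality, and its restriction to a subgraph is dominated by the wired measure there~\cite{Grimmett}. Applying~\cite[Theorem 1]{DHN} to the four rectangles that form an annulus, and using FKG, gives the following.

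\begin{theorem}[\cite{DHN}]\label{thm-RSW}
There is $c>0$ such that, for every integer $t\ge1$, under the critical wired FK-Ising measure on $[-2t,2t]^2$, with probability at least $c$ no open path joins $[-t,t]^2$ to the boundary.
\end{theorem}

Let $\langle\cdot\rangle_h$ be the unique infinite-volume state on $\Z^2$ at $(\beta_c,h)$, and let $\langle\cdot\,;\cdot\rangle_h$ denote covariance.

\begin{theorem}[\cite{Wu,DHN}; {\cite[Theorem 1]{CJN}}]\label{thm-twopoint}
Let $r=d(x,y)\ge1$. Then $cr^{-1/4}\le\langle\sigma_x\sigma_y\rangle_0\le Cr^{-1/4}$. Moreover, for every $h_0$ there are $c,C$ such that
\[ \langle\sigma_x;\sigma_y\rangle_h\le Cr^{-1/4}\exp(-c|h|^{8/15}r)\qquad\text{for all }|h|\le h_0. \]
\end{theorem}

The second bound is due to Camia, Jiang and Newman. They state it for fields in $(0,1]$, and GHS and spin-flip symmetry extend it to any bounded range.

\section{Polynomial mixing at fixed magnetization}

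The recursion is carried out for exchanges of arbitrary range. For finite $U\subset\G$, let $\gamma(U)$ be the smallest constant such that, for all $\tau$, $k$ and $f$, the measure $\nu=\nu_{U,k}^\tau$ satisfies
\[ \var_\nu(f)\le\gamma(U)\,\cD_U(f),\qquad\text{where}\quad\cD_U(f)=\sum_{x,y\in U}\nu\big((\nabla_{xy}f)^2\big). \]
Conditioning $\nu$ on the spins outside $V\subset U$ gives a canonical measure on $V$. Therefore, under $\nu$,
\begin{equation}\label{eq-sub}
\cV_V(f)\le\gamma(V)\,\cD_U(f).
\end{equation}
An \emph{$\ell$-system} is a union $U$ of pairwise separated $\ell$-blocks with $|U|\le128\ell^2$. It has at most $128$ blocks, and these may be far apart. We will deduce Theorem~\ref{thm-main} from the following statement.

\begin{theorem}\label{thm-system}
There is an absolute constant $C$ such that $\gamma(U)\le(2\ell)^C$ whenever $\ell$ is a power of $2$ and $U$ is an $\ell$-system.
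\end{theorem}

\subsection{A canonical spatial-mixing result and proof of Theorem~\ref{thm-main}}
Suppose that a block of an $\ell$-system $U$ has a side longer than $4\ell$, say the horizontal one. Number its columns from the left, starting anywhere if that side wraps. Let $L_1$ and $L_2$ be its columns numbered $\ell+1$ and $2\ell+2$. We call these a pair of \emph{cutting lines}, and define such pairs of rows in the same way. Note that $d(L_1,L_2)=\ell+1$, and that $U\setminus L_1$, $U\setminus L_2$ and $U\setminus(L_1\cup L_2)$ are again $\ell$-systems.

We need three equilibrium results, whose proofs occupy Sections~\ref{sec-ratio}--\ref{sec-dilute}.

\begin{theorem}\label{thm-canonical}
For every $\rho>0$ there are $\kappa>0$ and $\ell_0$ such that the following holds. Let $U$ be an $\ell$-system with $\ell\ge\ell_0$ and cutting lines $L_1,L_2$. If $\rho\le k/|U|\le1-\rho$, then for every $\tau$ the measure $\nu=\nu_{U,k}^\tau$ satisfies
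\[ \nu(\sigma_{L_1}=a,\ \sigma_{L_2}=a')\ge\kappa\,\nu(\sigma_{L_1}=a)\,\nu(\sigma_{L_2}=a')\qquad\text{for all }a,a'. \]
\end{theorem}

\begin{proposition}\label{prop-dilute}
There are absolute constants $\rho_0>0$ and $C$ such that, for every finite $U$, every $\tau$ and every $k$ with $\min\{k,|U|-k\}\le\rho_0|U|$:
\begin{enumerate}
\item[(i)] the measure $\nu=\nu_{U,k}^\tau$ satisfies $\var_\nu(f)\le C\cD_U(f)$ for all $f$;
\item[(ii)] for some $h\in\R$, the sequence $Z_U^\tau(j)e^{hj}$ attains its maximum at $j=k$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop-concave}
There is an absolute constant $C$ such that, for every $\ell$, every $\ell$-block $B$ and every $\tau$, some log-concave sequence $\hat Z$ satisfies $Z_B^\tau(k)\le\hat Z(k)\le CZ_B^\tau(k)$ for $0\le k\le|B|$.
\end{proposition}

These results give the two steps of the recursion.

\begin{claim}\label{clm-cut}
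If $\ell$ exceeds an absolute constant and $L_1,L_2$ are cutting lines of an $\ell$-system $U$, then $\gamma(U)\le C\max\{1,\gamma(U\setminus L_1),\gamma(U\setminus L_2)\}$.
\end{claim}

\begin{proof}
When $\rho_0\le k/|U|\le1-\rho_0$, combine Theorem~\ref{thm-canonical}, Fact~\ref{fact-two} and~\eqref{eq-sub}. For all other $k$ use Proposition~\ref{prop-dilute}(i).
\end{proof}

\begin{claim}\label{clm-pair}
If $U$ is an $\ell$-system with blocks $B_1,\dots,B_q$, where $q\ge2$, then
\[ \gamma(U)\le C\max_{i<j}\gamma(B_i\cup B_j). \]
\end{claim}

\begin{proof}
Fix $\nu=\nu_{U,k}^\tau$. Since the blocks are separated, the law $\pi$ of $\mathbf N=(N_{B_1},\dots,N_{B_q})$ is proportional to $\prod_iZ_{B_i}^\tau(k_i)$ on the set of vectors with $0\le k_i\le|B_i|$ and $\sum_ik_i=k$. Define $\hat\pi$ in the same way from the log-concave sequences $\hat Z_i$ of Proposition~\ref{prop-concave}. As $q\le128$, the measures $\pi$ and $\hat\pi$ are within a constant factor of each other.

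Consider the chain that picks a uniform pair of coordinates and resamples them from $\hat\pi$ given the rest. When $k_i+k_j=t$, the new value $X_t$ of $k_i$ has law proportional to $\hat Z_i(\cdot)\hat Z_j(t-\cdot)$. By log-concavity, $\hat Z_j(t+1-b)/\hat Z_j(t-b)$ is increasing in $b$, so $X_{t+1}$ stochastically dominates $X_t$. Exchanging $i$ and $j$ shows that $t+1-X_{t+1}$ dominates $t-X_t$. (This is Efron's monotonicity~\cite{Efron}.) The quantile coupling therefore has $X_t\le X_{t+1}\le X_t+1$.

Call two vectors adjacent if they differ by moving one particle from some block $i$ to some block $j$. This makes the state space a connected graph. Updating the pair $\{i,j\}$ coalesces two such vectors. By the coupling just described, any other update leaves them adjacent. Hence the gap is at least $\binom q2^{-1}$. Passing back from $\hat\pi$ to $\pi$, we obtain for every $F$
\begin{equation}\label{eq-counts}
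\var_\pi(F)\le C\sum_{i<j}\pi\big(\var_\pi(F\mid k_l,\ l\ne i,j)\big).
\end{equation}

Take $F=\nu(f\mid\mathbf N)$. Given $\mathbf N$, the blocks are independent and the law of each depends only on its own count. Thus, if $f_{ij}=\nu(f\mid\sigma_{U\setminus(B_i\cup B_j)})$, then $\nu(f_{ij}\mid\mathbf N)$ is a function of the counts other than the $i$th and $j$th. By Jensen's inequality, the $(i,j)$ term of~\eqref{eq-counts} is at most
\[ \nu\big(\nu(f-f_{ij}\mid\mathbf N)^2\big)\le\cV_{B_i\cup B_j}(f). \]
Conditional independence and the Efron--Stein inequality also give $\nu(\var_\nu(f\mid\mathbf N))\le\sum_i\cV_{B_i}(f)$. Altogether $\var_\nu(f)\le C\sum_{i<j}\cV_{B_i\cup B_j}(f)$, and~\eqref{eq-sub} finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-system}}]
Let $\gamma_\ell$ be the supremum of $\max\{1,\gamma(U)\}$ over $\ell$-systems $U$. For bounded $\ell$ it is bounded by an absolute constant. Indeed, in that case any two configurations with $k$ particles are joined by a bounded number of exchanges, and each has probability bounded below.

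For large $\ell$, apply Claim~\ref{clm-cut} repeatedly until no side is longer than $4\ell$, treating the wrapping sides first. There are at most $256$ wrapping sides, and each later cut raises the number of blocks by one. So the process ends after at most $384$ cuts, whichever line is removed each time. All blocks then have sides in $[\ell,4\ell]$, so any one or two of them form an $(\ell/2)$-system. Claim~\ref{clm-pair} now yields $\gamma_\ell\le C\gamma_{\ell/2}$, and the theorem follows by induction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-main}}]
The set $\Lambda$ is an $\ell$-block for a power of two $\ell\le n$, so $\gamma(\Lambda)\le(2n)^C$. It remains to compare $\cD_\Lambda$ with $\cE$. A crude form of the usual moving-particle argument (cf.~\cite{LY,BBD}) suffices.

Fix $x\ne y$ and a self-avoiding path $x=z_0,\dots,z_p=y$ in $\Lambda$ with $p\le2n$. Suppose that $x$ is occupied and $y$ is empty; the opposite case is symmetric. Slide the last particle on the path forward to $y$. Then slide the preceding particle to the site just vacated, and continue until the particle from $x$ has moved. This transforms $\sigma$ into $\sigma^{xy}$ using each edge of the path once.

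Every intermediate configuration differs from $\sigma$ in at most four sites, all on the path. Its weight is therefore comparable to that of $\sigma$, and it arises from at most $Cn^4$ choices of $\sigma$. By Cauchy--Schwarz, $\nu((\nabla_{xy}f)^2)\le Cn^5\cE(f)$. Hence $\cD_\Lambda(f)\le Cn^9\cE(f)$, which bounds the inverse gap. The bound on the mixing time follows from $t_{\mathrm{mix}}\le Cn^2\gap^{-1}$.
\end{proof}

\subsection{Spatial mixing in an arbitrary external field}\label{sec-ratio}
The next result is our version of the spatial-mixing estimate of~\cite{LS}. For ratio bounds of this kind at zero field, see~\cite{HWu} and~\cite[Appendix A]{HPX}. Boundary conditions are included here, since they act as external fields.

\begin{theorem}\label{thm-ratio}
For every $D\ge1$ there is $C_D$ such that the following holds. Let $\mu$ be the Ising measure on a finite $U\subset\G$ with $0\le\beta\le\beta_c$ and arbitrary real fields. Let $A,A'\subset U$ satisfy $d(A,A')\ge r\ge1$ and $\operatorname{diam}A\le Dr$. Then for all $a,a'$,
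\[ C_D^{-1}\le\frac{\mu(\sigma_A=a,\ \sigma_{A'}=a')}{\mu(\sigma_A=a)\,\mu(\sigma_{A'}=a')}\le C_D. \]
By taking limits, the same holds for $\langle\cdot\rangle_h$ and finite $A,A'\subset\Z^2$.
\end{theorem}

\begin{proof}
We may assume that both sets are nonempty. Let $p(a,a')$ be the joint law, write $\pm$ for the constant configurations, and set
\[ \psi(a,a')=\log\frac{p(a,a')\,p(-,-)}{p(a,-)\,p(-,a')},\qquad J=\tfrac14\psi(+,+). \]
Log-supermodularity of $p$ makes $\psi$ increasing in each argument, so $0\le\psi\le4J$. Thus $p$ is a product measure reweighted by a function whose values are within a factor $e^{4J}$ of each other. It follows that the ratio in the theorem lies in $[e^{-8J},e^{8J}]$, and it remains to bound $J$.

Contract $A$ to one vertex and $A'$ to another. In the resulting Ising model the two new spins $b,b'$ have law proportional to $\exp(Jbb'+\alpha b+\alpha'b')$ for some $\alpha,\alpha'\in\R$. After we add the fields $-\alpha$ and $-\alpha'$ at these two vertices, their covariance is $\tanh J$. Theorem~\ref{thm-DSS} gives
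\[ \tanh J\le\phi(A\leftrightarrow A'), \]
where $\phi$ is the zero-field FK measure on $U$ in which each of $A$ and $A'$ is wired. We show that the right side is at most $1-c(D)$. By monotonicity we may take $\beta=\beta_c$.

If $r<20$, then $|A|$ is bounded in terms of $D$, and all edges leaving $A$ are closed with probability at least $c(D)$. Otherwise put $t=\lfloor r/10\rfloor$. Every path from $A$ to $A'$ visits the set $\{x:d(x,A)=\lfloor r/2\rfloor\}$. Cover this set by $O(D^2)$ squares of radius $t$ centered at points of the set. The concentric squares of radius $2t$ avoid $A\cup A'$, so an open path from $A$ to $A'$ crosses one of the resulting annuli. By Theorem~\ref{thm-RSW} and domination by the wired measure, each annulus is uncrossed with probability at least $c$. By FKG, all are uncrossed with probability at least $c^{O(D^2)}$.
\end{proof}

The recursion of~\cite{LS} now applies to the grand canonical measure in any field.

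\begin{corollary}\label{cor-blocks}
Let $\mu$ be as in Theorem~\ref{thm-ratio}, with $U$ contained in a rectangle whose sides are at most $M$. For $1\le t\le M$,
\[ \var_\mu(f)\le(2M/t)^C\max_Q\cV_{Q\cap U}(f), \]
where $Q$ ranges over rectangles with sides at most $t$.
\end{corollary}

\begin{proof}
For a rectangle $R$, choose $A,A'\subset R$ as follows. If a side of $R$ wraps, take two lines across that side at distance $\lfloor n/2\rfloor$. Otherwise regard $R$ as a subgraph of $\Z^2$, let $v\ge2$ be its longer side-length, and take the first and the last $\lceil v/3\rceil$ lines across that side. These are at distance at least $v/6$. Condition on the spins outside $R$ and apply Theorem~\ref{thm-ratio} and Fact~\ref{fact-two}. This gives
\[ \cV_{R\cap U}(f)\le C\max\big\{\cV_{(R\setminus A)\cap U}(f),\ \cV_{(R\setminus A')\cap U}(f)\big\}. \]
After at most two such steps no side wraps. Each later step multiplies the longer side by at most $2/3$, so $O(\log(2M/t))$ steps suffice.
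\end{proof}

\subsection{Boundary influence and moments}
In this subsection and the next, $|h|\le h_0$ and constants may depend on $h_0$. Define
\[ \xi=\xi(\ell,h)=\min\{\ell,|h|^{-8/15}\},\qquad s=s(\ell,h)=\ell\,\xi^{7/8}. \]
Here $\xi$ is the correlation length cut off at $\ell$, and $s$ will be the order of the standard deviation of $N$ in an $\ell$-block. Note that $\xi\ge c$ and $s\ge c\ell$.

Let $S_r(x)=\{y:d(x,y)<r\}$, and write $S_r=S_r(0)\subset\Z^2$. Put $\Delta(0)=1$, and for $r\ge1$ put
\[ \Delta(r)=\mu_{S_r,h}^+(\eta_0)-\mu_{S_r,h}^-(\eta_0). \]

\begin{claim}\label{clm-influence}
For all integers $r\ge0$ we have $\Delta(r)\le C(1+r)^{-1/8}\exp(-c|h|^{8/15}r)$.
\end{claim}

\begin{proof}
By symmetry assume $h\ge0$, and write $\langle\cdot\rangle=\langle\cdot\rangle_h$. For $r\ge1$ put $g=\langle\sigma_0;\sigma_{(2r,0)}\rangle$. Since $\Delta$ is nonincreasing, Theorem~\ref{thm-twopoint} reduces the claim to the bound $\Delta(3r)\le C\sqrt g$.

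Let $I$ be the side of $\partial S_{2r}$ that lies in the column $\{x_1=2r\}$. Work first in a large free box that is symmetric about its column $L=\{x_1=r\}$, and let $F=\E(\sigma_0\mid\sigma_L)$. By the Markov property and reflection symmetry, $\var(F)$ equals the covariance of $\sigma_0$ and $\sigma_{(2r,0)}$. Theorem~\ref{thm-ratio}, applied to $I$ and $L$, gives
\[ \E(\sigma_0\mid\sigma_I=+)-\E\sigma_0=\E(F-\E F\mid\sigma_I=+)\le C\,\E|F-\E F|\le C\sqrt{\var(F)}. \]
Letting the box grow, we get $\langle\sigma_0\mid\sigma_I=+\rangle-\langle\sigma_0\rangle\le C\sqrt g$. By GHS, the increase of $\langle\sigma_0\rangle$ caused by adding several nonnegative fields is at most the sum of the separate increases. Sending the fields on the four sides of $\partial S_{2r}$ to infinity yields
\begin{equation}\label{eq-plus}
\mu_{S_{2r},h}^+(\sigma_0)-\langle\sigma_0\rangle\le C\sqrt g.
\end{equation}

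To treat the minus boundary, let $\Phi(\sigma)=\mu_{S_{2r},h}^+(\sigma_0)-\mu_{S_{2r},h}^\sigma(\sigma_0)$. This is a nonnegative function of the spins on $\partial S_{2r}$, and $\langle\Phi\rangle$ is the left side of~\eqref{eq-plus}. Theorem~\ref{thm-ratio}, applied to $\partial S_{2r}$ and $\partial S_{3r}$, gives
\[ 2\Delta(3r)\le\mu_{S_{2r},h}^+(\sigma_0)-\mu_{S_{3r},h}^-(\sigma_0)=\langle\Phi\mid\sigma_{\partial S_{3r}}=-\rangle\le C\langle\Phi\rangle\le C\sqrt g.\qedhere \]
\end{proof}

The moment bound below uses the familiar device of surrounding points by disjoint squares, as in~\cite{FM}.

\begin{claim}\label{clm-moments}
For every $\ell\ge1$, every $\ell$-block $B$ and all boundary conditions $\tau,\tau'$,
\begin{align}
|\mu_{B,h}^\tau(N)-\mu_{B,h}^{\tau'}(N)|&\le Cs,\label{eq-shift}\\
\mu_{B,h}^\tau\big((N-\mu_{B,h}^\tau(N))^4\big)&\le Cs^4.\label{eq-fourth}
\end{align}
\end{claim}

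\begin{proof}
For $x,y\in B$ let $d_x=d(x,\G\setminus B)$ and $d_{xy}=\lfloor d(x,y)/2\rfloor$. If $B$ is the whole torus, set $d_x=\infty$ and $\Delta(\infty)=0$. For $r\le8\ell$, Claim~\ref{clm-influence} gives $\Delta(r)\le C(1+r)^{-1/8}e^{-cr/\xi}$. At most $C\ell$ sites share a given finite value of $d_x$. Consequently
\begin{equation}\label{eq-sums}
\begin{gathered}
\sum_{x\in B}\Delta(d_x)\le C\ell\xi^{7/8}=Cs,\qquad \max_{x\in B}\sum_{y\in B}\Delta(d_{xy})\le C\xi^{15/8}\le Cs,\\
\sum_{x,y\in B}\Delta(d_{xy})^2\le C\ell^2\xi^{7/4}=Cs^2.
\end{gathered}
\end{equation}
By monotonicity, a change of boundary condition moves the mean of $\eta_x$ by at most $\Delta(d_x)$. This proves~\eqref{eq-shift}.

Given $x_1,\dots,x_4\in B$, let $r_i=\min\{d_{x_i},\min_{j\ne i}d_{x_ix_j}\}$. The squares $S_{r_i}(x_i)$, which are empty when $r_i=0$, lie in $B$ and are pairwise separated. None of them contains an $x_j$ with $j\ne i$. Given the spins outside these squares, the $\eta_{x_i}$ are independent, and the conditional mean of $\eta_{x_i}$ is within $\Delta(r_i)$ of its mean. Hence
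\[ \Big|\E\prod_{i=1}^4(\eta_{x_i}-\E\eta_{x_i})\Big|\le\prod_{i=1}^4\Delta(r_i). \]
If $r_i=d_{x_i}$, draw an arrow from $i$ to a symbol $\partial$. Otherwise draw an arrow from $i$ to the $j\ne i$ that minimizes $d(x_i,x_j)$, breaking ties by a fixed order on unordered pairs. Every directed cycle then has length two.

Fix one of the finitely many arrow patterns, and sum the corresponding product over all of $B^4$. Successively sum out the indices that have no incoming arrow. By~\eqref{eq-sums}, each contributes at most $Cs$. What remains is a union of two-cycles, each contributing at most $Cs^2$. The total is at most $Cs^4$.
\end{proof}

\subsection{Local limit estimates for the number of particles}

\begin{theorem}\label{thm-local}
Let $B$ be an $\ell$-block with $\ell\ge4$, let $|h|\le h_0$, and let $\P=\mu_{B,h}^\tau$ for an arbitrary $\tau$.
\begin{enumerate}
\item[(i)] We have $cs^2\le\var(N)\le Cs^2$, and $\P(N=k)\le C/s$ for all $k$.
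\item[(ii)] For every $K$ there are $c_K>0$ and $\ell_K$, depending only on $K$ and $h_0$, such that if $\ell\ge\ell_K$, then $\P(N=k)\ge c_K/s$ for every integer $k$ with $|k-\E N|\le Ks$.
\end{enumerate}
\end{theorem}

For (i) we bound the characteristic function by conditioning on the complement of many squares. This goes back to Dobrushin and Tirozzi~\cite{DT}. Camia, Garban and Newman~\cite{CGN} used squares whose size depends on the frequency to study the critical scaling limit.

\begin{proof}[Proof of Theorem~\ref{thm-local}(i)]
We show that
\begin{equation}\label{eq-char}
|\E e^{i\theta N}|\le\exp\big(-c\min\{s^2\theta^2,\,s|\theta|\}\big)\qquad\text{for }|\theta|\le\pi.
\end{equation}
Letting $\theta\to0$ then gives the lower bound on the variance, and Fourier inversion gives $\P(N=k)\le C/s$. The upper bound on the variance follows from~\eqref{eq-fourth}.

Let $Q\subset\Z^2$ be a square of side $r$ with a boundary condition in $\{\pm1\}^{\partial Q}$. Let $Q'$ be the set of its sites at distance at least $r/4$ from $\partial Q$, so that $|Q'|\ge r^2/4$. At $h=0$, the FKG inequality and Theorems~\ref{thm-ratio} and~\ref{thm-twopoint} give in turn
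\[ \var(N_Q)\ge\var(N_{Q'})\ge c\,\langle N_{Q'};N_{Q'}\rangle_0\ge cr^{15/4}. \]
The derivative of $\var(N_Q)$ in $h$ is the third central moment, which is $O(r^{45/8})$ by~\eqref{eq-fourth}. So for a small constant $\delta>0$, the bound $\var(N_Q)\ge cr^{15/4}$ persists for $|h|\le\delta r^{-15/8}$. If $N_Q'$ is an independent copy of $N_Q$, then~\eqref{eq-fourth} also gives
\[ |\E e^{i\theta N_Q}|^2=\E\cos\big(\theta(N_Q-N'_Q)\big)\le1-\theta^2\var(N_Q)+C\theta^4r^{15/2}. \]
After decreasing $\delta$, we conclude that
\begin{equation}\label{eq-square}
|\E e^{i\theta N_Q}|\le\exp(-c\theta^2r^{15/4})
\end{equation}
whenever $\max\{|h|,|\theta|\}\le\delta r^{-15/8}$. For $r=1$, \eqref{eq-square} holds for all $|h|\le h_0$ and $|\theta|\le\pi$, because $N_Q$ is then Bernoulli with parameter bounded away from $0$ and $1$.

Now let $r$ be the integer part of $\min\{\ell/4,(\delta/\max\{|h|,|\theta|\})^{8/15}\}$, or $r=1$ if that is zero. Then $r\ge c\min\{\xi,|\theta|^{-8/15}\}$. The block $B$ contains at least $c(\ell/r)^2$ separated squares of side $r$, together with their boundaries. Conditioning on the spins outside these squares and using~\eqref{eq-square} gives
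\[ -\log|\E e^{i\theta N}|\ge c\ell^2\theta^2\min\{\xi^{7/4},|\theta|^{-14/15}\}. \]
If $|\theta|\le\xi^{-15/8}$, the right side is $cs^2\theta^2$. Otherwise it is $c\ell^2|\theta|^{16/15}\ge c\ell^2|\theta|\xi^{-1/8}\ge cs|\theta|$. This proves~\eqref{eq-char}.
\end{proof}

At criticality $N$ is not asymptotically Gaussian, so (ii) does not follow directly from a local central limit theorem. We apply such a theorem conditionally on a grid, and use Corollary~\ref{cor-blocks} to show that the conditional mean cannot avoid a neighborhood of $k$.

\begin{proof}[Proof of Theorem~\ref{thm-local}(ii)]
\emph{Step 1: the case $k=\E N$.}
Let $\epsilon>0$ be a small constant, to be chosen depending only on $h_0$, and assume that $\ell'=\lfloor\epsilon\ell\rfloor\ge4$. Choose a union $\Gamma$ of rows and columns of $B$, spaced at least $\ell'+1$ apart, such that $B\setminus\Gamma$ consists of $q$ separated $\ell'$-blocks. Then $q$ has order $\epsilon^{-2}$. Put $t=s(\ell',h)$, so that $(\epsilon/2)^{15/8}s\le t\le s$. Define
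\[ G=\E(N\mid\sigma_\Gamma),\qquad H=\{|G-k|\le t\sqrt q\}. \]

Given $\sigma_\Gamma$, the variable $N-G$ is a sum of $q$ independent centered variables. By part (i) and~\eqref{eq-fourth}, each has variance of order $t^2$ and fourth moment $O(t^4)$. So the conditional variance $v$ has order $qt^2$. Let $\chi(u)$ be the conditional characteristic function of $(N-G)/\sqrt v$. Lyapunov's theorem shows that $\chi(u)\to e^{-u^2/2}$ as $q\to\infty$, uniformly in all other parameters and for $u$ in compact sets. By~\eqref{eq-char}, $|\chi(u)|\le\exp(-c\min\{u^2,|u|\})$ for $|u|\le\pi\sqrt v$. Fourier inversion therefore gives
\[ \sqrt{2\pi v}\;\P(N=k\mid\sigma_\Gamma)=e^{-(k-G)^2/(2v)}+o(1) \]
uniformly as $q\to\infty$. For all small enough $\epsilon$ it follows that
\begin{equation}\label{eq-onH}
\P(N=k)\ge\frac{c\,\P(H)}{t\sqrt q}.
\end{equation}

It remains to bound $\P(H)$ from below. A rectangle $Q$ with sides at most $\ell'$ contains $O(\ell')=O(t)$ sites of $\Gamma$, and it meets the boundaries of a bounded number of the $\ell'$-blocks. By~\eqref{eq-shift}, changing the spins in $Q$ changes $G$ by at most $C_1t$, where $C_1$ does not depend on $\epsilon$. Fix $\epsilon$ so small that~\eqref{eq-onH} holds and $\sqrt q\ge C_1$.

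Let $f=\one\{G>k\}$. Suppose that the spins outside $Q$ are such that $f$ is not constant as a function of the spins in $Q$. Then $H$ holds whatever the spins in $Q$ are. Thus $\cV_{Q\cap B}(f)\le\P(H)$, and Corollary~\ref{cor-blocks} gives
\begin{equation}\label{eq-cheeger}
\P(G>k)\,\P(G\le k)\le C(\epsilon)\,\P(H).
\end{equation}
If $\P(H)\le\frac12$, then $\E|G-k|\ge t/2$. Since $\E G=k$, both $\E(G-k)_+$ and $\E(G-k)_-$ are then at least $t/4$. As $\var(G)\le\var(N)\le Cs^2$, Cauchy--Schwarz shows that both factors on the left of~\eqref{eq-cheeger} are at least $ct^2/s^2$. So in every case $\P(H)\ge c(\epsilon)$, and~\eqref{eq-onH} gives $\P(N=k)\ge c/s$.

\emph{Step 2: changing the field.}
Write $\P_u=\mu_{B,u}^\tau$ and $b(u)=\max\{\ell^{-15/8},|u|\}$, so that $s(\ell,u)=\ell\,b(u)^{-7/15}$. Let $T\ge1$ and $|u-h|\le T/s$. For $\ell$ large in terms of $T$ we have $|u|\le h_0+1$, and we use the preceding results with $h_0+1$ in place of $h_0$.

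Since $T/s=Tb(h)\xi/\ell$, we have $b(u)\le(1+T)b(h)$. If $\xi\le\ell/(2T)$, then $b(u)\ge b(h)/2$. Otherwise $b(u)\ge\ell^{-15/8}\ge(2T)^{-15/8}b(h)$. Hence
\[ (1+T)^{-7/15}s\le s(\ell,u)\le(2T)^{7/8}s. \]
By part (i), $\frac{d}{du}\E_uN=\var_u(N)\ge c(1+T)^{-14/15}s^2$. Moving $u$ from $h$ by $T/s$ in either direction therefore moves the mean by at least $cT(1+T)^{-14/15}s$. This exceeds $Ks$ for a suitable $T=T(K,h_0)$. So some $u$ with $|u-h|\le T/s$ has $\E_uN=k$. By Step 1 and Jensen's inequality,
\[ \P_h(N=k)=\P_u(N=k)\,\E_he^{(u-h)(N-k)}\ge\frac{c\,e^{-TK}}{s(\ell,u)}\ge\frac{c_K}{s}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm-canonical} (spatial mixing at fixed magnetization)}
Choose $h$ so that $\mu=\mu_{U,h}^\tau$ has $\mu(N)=k$. Given all other spins, the odds that a site is occupied lie between $e^{h-8\beta}$ and $e^{h+8\beta}$. Hence
\begin{equation}\label{eq-h0}
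|h|\le h_0:=8\beta+\log(1/\rho).
\end{equation}
Let $s=s(\ell,h)$ and $L=L_1\cup L_2$, and let $B_1,\dots,B_q$ be the blocks of $U\setminus L$. Given $\sigma_L=\zeta$, we have $N=N_L+\sum_iN_{B_i}$ with independent summands.

By~\eqref{eq-shift} and the bound $|L|\le16\ell\le Cs$, the conditional mean $\mu(N\mid\sigma_L=\zeta)$ varies by at most $Cs$ as $\zeta$ varies. Its average is $k$, so it is within $Cs$ of $k$ for \emph{every} $\zeta$. By Chebyshev's inequality, $\sum_{i\ge2}N_{B_i}$ is within $Cs$ of its conditional mean with conditional probability at least $\frac12$. On that event, the value of $N_{B_1}$ that makes $N=k$ is within $Cs$ of the conditional mean of $N_{B_1}$. Applying both parts of Theorem~\ref{thm-local} to $B_1$, we get for large $\ell$
\[ c/s\le\mu(N=k\mid\sigma_L=\zeta)\le C/s\qquad\text{for all }\zeta. \]
The same bounds hold for the average $\mu(N=k)$. By Bayes' rule, the laws of $\sigma_L$ under $\nu$ and under $\mu$ are within a constant factor of each other, and so are their marginals on $L_1$ and on $L_2$. Under $\mu$ the required inequality is Theorem~\ref{thm-ratio} with $D=8$. \qed

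\subsection{Proofs of Propositions~\ref{prop-dilute} and~\ref{prop-concave} (low density and log-concavity)}\label{sec-dilute}

\begin{proof}[Proof of Proposition~\ref{prop-dilute}]
By flipping all spins we may assume that $k\le\rho_0|U|$. The case $k=0$ is trivial. Write $\nu_j=\nu_{U,j}^\tau$, and identify a configuration with its set $P$ of particles. For $x\in U$ let $u_x(P)=w(P\cup\{x\})/w(P)$ if $x\notin P$, and $u_x(P)=0$ if $x\in P$. Let $W(P)=\sum_xu_x(P)$.

The nonzero $u_x$ lie in $[e^{-8\beta},e^{8\beta}]$, and adding a particle changes at most five of the $u_x$. So there is an absolute constant $C_1\ge1$ with $|W(P)-W(P')|\le C_1|P\triangle P'|$ for all $P,P'$, and
\begin{equation}\label{eq-TV}
\Big\|\frac{u(P)}{W(P)}-\frac{u(P')}{W(P')}\Big\|_{\mathrm{TV}}\le\frac{C_1|P\triangle P'|}{|U|}\qquad\text{if }|P|,|P'|\le|U|/2.
\end{equation}

Let $1\le j\le|U|/(4C_1)$, and label the particles in a uniformly random order. Consider the chain that picks a uniform label in $\{1,\dots,j\}$, removes that particle, and reinserts it at $x$ with probability proportional to $u_x$. This is a heat-bath chain for the labeled version of $\nu_j$. Couple it with a second copy that has $b\in\{0,1\}$ additional particles which never move. Use the same label in both copies, and an optimal coupling of the insertions. If $X$ is the number of labels in $\{1,\dots,j\}$ whose two positions differ, then by~\eqref{eq-TV} its expectation after one step is at most
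\begin{equation}\label{eq-contract}
\Big(1-\frac1j\Big)X+\frac{C_1(2X+b)}{|U|}\le\Big(1-\frac1{2j}\Big)X+\frac b{4j}.
\end{equation}
With $b=0$, this shows that the gap is at least $1/(2j)$. Each exchange has transition probability at most $1/j$, so $\var_{\nu_j}(f)\le\cD_U(f)$. This proves (i), provided that $\rho_0\le1/(4C_1)$.

With $b=1$, start the copies from the labeled versions of $\nu_j$ and $\nu_{j+1}$. Both laws are preserved, and~\eqref{eq-contract} gives $\limsup\E X\le\frac12$ as time tends to infinity. The two particle sets differ in at most $2X+1$ sites, so
\[ |\nu_{j+1}(W)-\nu_j(W)|\le2C_1. \]
This also holds trivially for $j=0$. Now consider the ratios
\[ R_j=\frac{Z_U^\tau(j+1)}{Z_U^\tau(j)}=\frac{\nu_j(W)}{j+1},\qquad0\le j<|U|, \]
and put $\rho_1=e^{-8\beta}/(4C_1)$. We have $W\ge e^{-8\beta}|U|/2$ when at most half of the sites are occupied. So for $1\le j\le\rho_1|U|$,
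\[ \frac{R_j}{R_{j-1}}\le\frac j{j+1}\Big(1+\frac1{\rho_1|U|}\Big)\le1. \]
For $j>\rho_1|U|$ we have $R_j\le e^{8\beta}/\rho_1$. Set $\rho_0=e^{-16\beta}\rho_1/4$. For $1\le k\le\rho_0|U|$ we then have $R_k\ge e^{-8\beta}|U|/(4k)\ge e^{8\beta}/\rho_1$. Consequently $R_j\ge R_k$ for $j\le k$, and $R_j\le R_k$ for $j\ge k$. This proves (ii) with $h=-\log R_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-concave}]
Write $Z=Z_B^\tau$ and define
\[ \hat Z(k)=\inf_{h\in\R}\max_jZ(j)e^{h(j-k)}=Z(k)\inf_{h\in\R}\frac{\max_j\mu_{B,h}^\tau(N=j)}{\mu_{B,h}^\tau(N=k)}. \]
Then $\hat Z\ge Z$, and $\log\hat Z$ is concave because it is an infimum of affine functions of $k$. If $\min\{k,|B|-k\}\le\rho_0|B|$, then $\hat Z(k)=Z(k)$ by Proposition~\ref{prop-dilute}(ii). Otherwise choose $h$ with $\mu_{B,h}^\tau(N)=k$. It is bounded as in~\eqref{eq-h0}, so for large $\ell$ Theorem~\ref{thm-local} bounds the last ratio by an absolute constant. For bounded $\ell$, take $h=0$.
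\end{proof}

This completes the proof of Theorem~\ref{thm-main}.

\section{A polynomial lower bound and arbitrary external fields}\label{sec-lower}

\subsection{A lower bound with the predicted exponent}

\begin{theorem}\label{thm-lower}
In the setting of Theorem~\ref{thm-main}, let $m=2k/n^2-1$. For every $\delta>0$ there is $c=c(\delta)>0$ such that, if $|m|\le1-\delta$, then
\[ \gap^{-1}\ge c\min\{n^{15/4},\ n^2|m|^{-14}\}. \]
In particular $\gap^{-1}\ge cn^{15/4}$ when $|m|\le n^{-1/8}$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Choose $h$ so that $\mu=\mu_{\Lambda,h}^\tau$ has $\mu(N)=k$. As in~\eqref{eq-h0}, $|h|$ is bounded in terms of $\delta$. Let $\xi=\xi(n,h)$ and $s=s(n,h)$.

Take two squares $Q,Q'\subset\Lambda$ of side $\lfloor n/8\rfloor$ at distance at least $n/4$, and let
\[ f=\sum_{x\in\Lambda}\big(1-8d(x,Q)/n\big)_+\,\eta_x. \]
A nearest-neighbor exchange changes $f$ by at most $8/n$, so $\cE(f)\le C$.

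Under $\mu$, condition on the spins outside $Q\cup Q'$. Then $f-N_Q$ is determined, while $N_Q$ and $N_{Q'}$ are independent. By Theorem~\ref{thm-local}(i), each of them has point masses at most $C/s$. For $a\in\R$ and $\epsilon>0$ it follows that
\[ \mu(|f-a|\le\epsilon s,\ N=k)\le C(\epsilon s+1)/s^2. \]
Theorem~\ref{thm-local}(ii) gives $\mu(N=k)\ge c/s$. So for a small constant $\epsilon$ and large $n$, we have $\nu(|f-a|\le\epsilon s)\le\frac12$ for all $a$. Thus $\var_\nu(f)\ge cs^2$, and~\eqref{eq-gap} yields $\gap^{-1}\ge cn^2\xi^{7/4}$.

If $\xi=n$ we are done. Otherwise $\xi=|h|^{-8/15}$, and integrating the variance bound of Theorem~\ref{thm-local}(i) from $0$ to $h$ gives
\[ |k-\mu_{\Lambda,0}^\tau(N)|\ge c|h|s^2=cn^2\xi^{-1/8}. \]
Spin-flip symmetry and~\eqref{eq-shift} with $\tau'=-\tau$ give $|\mu_{\Lambda,0}^\tau(N)-n^2/2|\le Cn^{15/8}$. Hence $\xi^{-1/8}\le C(|m|+n^{-1/8})$, and so $\xi^{7/4}\ge c\min\{n^{7/4},|m|^{-14}\}$.
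\end{proof}

\subsection{Glauber dynamics in an arbitrary field}
The Dirichlet form of heat-bath Glauber dynamics is $\sum_x\cV_{\{x\}}(f)$. Corollary~\ref{cor-blocks} with $t=1$ therefore extends the polynomial bound of~\cite{LS} to fields of any size and sign.

\begin{corollary}
There is an absolute constant $C$ such that, for every $0\le\beta\le\beta_c$, every subset $U$ of an $n\times n$ box or torus and all real fields $(g_x)_{x\in U}$, heat-bath Glauber dynamics on $U$ has inverse gap at most $(2n)^C$.
\end{corollary}

\section{Concluding remarks and open problems}

\begin{itemize}
\item At half filling, the inverse gap of critical Kawasaki dynamics lies between $cn^{15/4}$ and $n^C$. The lower bound is expected to be sharp. A recursion that loses an unspecified constant at each scale cannot show this.
\item The crossing estimates are not the only two-dimensional ingredient. Theorem~\ref{thm-canonical} also relies on~\eqref{eq-shift}. At a fixed nonzero field in dimension $d$, the boundary moves the mean of $N$ by order $\ell^{d-1}$, while the standard deviation has order $\ell^{d/2}$. For $d\ge3$ the first is much larger.
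\item Theorem~\ref{thm-ratio} allows arbitrary fields, whereas Theorem~\ref{thm-local} uses a constant one. It would be interesting to know whether Theorem~\ref{thm-main} holds in every bounded inhomogeneous field.
\item The conservative dynamics of the critical three-state Potts model is a natural next case. Crossing estimates are available there, but we do not know substitutes for Theorem~\ref{thm-DSS} and the GHS inequality.
\end{itemize}

\end{document}
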